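\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,esint,stmaryrd,enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1 (#2).}\ }

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\Sing}{\mathbf{S}}
\newcommand{\Db}{\overline{D}_p}
\newcommand{\Hs}{H^{1,p}_{\mathrm{strong}}}
\newcommand{\Hw}{H^{1,p}_{\mathrm{weak}}}
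\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\diam}{diam}

\title{Minimal connections of manifold-valued maps\\
and the relaxed $p$-Dirichlet energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $2\le p<n$ be integers, and let $u$ be a $W^{1,p}$-map from a bounded
Lipschitz domain of $\R^n$ into a closed manifold $\NN$. We prove that the
relaxed $p$-Dirichlet energy of $u$ equals its energy plus the infimal mass of
the rectifiable $(n-p)$-chains, with multiplicities in $\pi_p(\NN)$, that
connect its topological singularities. No topological condition is imposed on
the domain or on the target. In particular, $u$ is a weak limit of smooth maps
if and only if such a chain exists. This sharpens a theorem of Canevari and
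Orlandi, extends it to all dimensions and all targets, and shows that in their
setting weak approximability is equivalent to flatness of the singular set.
\end{abstract}

\section{Introduction}

\paragraph{Motivation and background.}
Throughout the paper, $\Omega\subseteq\R^n$ is a bounded Lipschitz domain,
$\NN$ is a closed, connected, smooth submanifold of a Euclidean space, and $p$
is an integer with $2\le p<n$. For $u\in W^{1,p}(\Omega,\NN)$ we write
$D_p(u):=\int_\Omega|\nabla u|^p\dd x$ and
\[
 \Db(u):=\inf\Big\{\liminf_{j\to\infty}D_p(\varphi_j)\colon
 \varphi_j\in C^\infty(\overline\Omega,\NN),\ \varphi_j\to u
 \text{ in }L^p(\Omega)\Big\}.
\]
The maps with $\Db(u)<+\infty$ form the sequential weak closure
$\Hw(\Omega,\NN)$ of the smooth maps. The strong closure $\Hs(\Omega,\NN)$ has
a purely topological description \cite{B91,HL,BPVS25}. The weak closure is
more elusive. It is the whole space when $\NN$ is $(p-1)$-connected
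\cite{Haj}, but Bethuel \cite{B20} and Detaille and Van Schaftingen
\cite{DVS24} have shown that it can be smaller, even when $\Omega$ is a ball.

The model for a description of $\Db$ is the case of $W^{1,2}(B^3,\Sph^2)$.
There, the gap between the relaxed energy and the energy is $8\pi$ times the
length of a minimal connection of the singularities \cite{BCL,BBC,GMS}.
Formulae of this type were obtained in all dimensions by Giaquinta and Mucci
\cite{GM}, for $p=2$ and simply connected targets with torsion-free $H_2$, and
by Mucci \cite{Mucci} for $\NN=\Sph^p$. These works use currents, and so they
need the singularities to be visible in homology. Beyond that setting, Hardt
and Rivi\`ere showed that, in dimension $n=p+1$, the Hopf singularities
\cite{HR03} and the rational homotopy singularities \cite{HR08} of a weak limit
of smooth maps are connected by rectifiable objects that they call scans. For
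closed domains of dimension $p$, Detaille and Van Schaftingen \cite{DVS25}
computed the exact cost of approximating a map from another homotopy class.

The result closest to ours is due to Canevari and Orlandi \cite{CO}. They
assume that $n=p+1$ and that
\begin{equation}\tag{H}\label{H}
 \text{the action of $\pi_1(\NN)$ on $\pi_p(\NN)$ is trivial.}
\end{equation}
They construct a singular set $\Sing(u)$ in a group of ``intersection chains'',
which is strictly larger than the group of flat $0$-chains, and prove that
\begin{equation}\label{COest}
 C_1\,\overline\F_\Omega(\Sing(u))\le\Db(u)
 \le C_2\big(D_p(u)+\overline\F_\Omega(\Sing(u))\big).
\end{equation}
Here $\overline\F_\Omega$ is a lower semicontinuous envelope of the flat norm
$\F_\Omega$, and it can be finite on chains that are not flat. They ask whether
$\Sing(u)$ is flat for all $u\in\Hw(\Omega,\NN)$, whether $\Db(u)-D_p(u)$ is
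comparable to $\overline\F_\Omega(\Sing(u))$, and what happens when $n>p+1$ or
when \eqref{H} fails. We answer these four questions for $p\ge2$.

\paragraph{Content of this paper.}
As in \cite{CO,DVS25}, the norm of a class $\sigma\in\pi_p(\NN)$ is
\begin{equation}\label{norm}
 |\sigma|:=\inf\Big\{\int_{\Sph^p}|\nabla v|^p\dd\HH^p\colon
 v\in C^\infty(\Sph^p,\NN)\text{ lies in the free homotopy class of }\sigma\Big\}.
\end{equation}
We consider chains $T$ that consist of an oriented $(n-p)$-rectifiable set
$E\subseteq\Omega$ and a multiplicity $\theta$ with values in $\pi_p(\NN)$.
We require the measure $\|T\|:=|\theta|\,\HH^{n-p}\mres E$ to have finite total
mass $\M(T)$. If \eqref{H} fails, the multiplicities are read through local
liftings of $u$ to the universal cover of $\NN$.

A generic $p$-dimensional surface meets $T$ at finitely many points. We write
$\partial T=\Sing(u)$ if, on the boundary of a generic $(p+1)$-cell, the signed
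multiplicities at these points add up to the homotopy class of $u$. We call $T$
a \emph{connection} for $u$ if, on the $p$-skeleton of a generic complex in
$\Omega$, the map obtained from $u$ by subtracting the corresponding bubbles
extends continuously to the whole complex. The precise statements are in
Definition~\ref{def:conn}. Let
\[
 \LL(u):=\inf\{\M(T)\colon T\text{ is a connection for }u\}\in[0,+\infty].
\]

\begin{theorem}\label{th:main}
 Let $2\le p<n$ be integers, $\Omega\subseteq\R^n$ a bounded Lipschitz domain
 and $\NN$ a closed, connected manifold. Let $u\in W^{1,p}(\Omega,\NN)$.
 \begin{enumerate}[label=(\roman*)]
  \item We have
  \[
   \Db(u)=\int_\Omega|\nabla u|^p\dd x+\LL(u).
  \]
  In particular, $u\in\Hw(\Omega,\NN)$ if and only if $u$ has a connection.
  \item Suppose that $\Omega$ is homotopy equivalent to a complex of dimension
  at most $p+1$, for instance that $n=p+1$ or that $\Omega$ is contractible.
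  Then $\LL(u)=\inf\{\M(T)\colon\partial T=\Sing(u)\}$.
  \item Suppose that the bounded subsets of $(\pi_p(\NN),|\cdot|)$ are finite.
  Let $\varphi_j\in C^\infty(\overline\Omega,\NN)$ have bounded energies, with
  $\varphi_j\to u$ in $L^p$ and $|\nabla\varphi_j|^p\dd x\rightharpoonup^*\mu$
  in $\Omega$. Then $u$ has a connection $T$ such that
  $\mu\ge|\nabla u|^p\dd x+\|T\|$. Moreover, the infimum $\LL(u)$ is attained
  whenever it is finite.
 \end{enumerate}
\end{theorem}

The hypothesis of (iii) follows from \eqref{H}; see \cite{DK} and
\cite[Proposition~4.1]{CO}. As an example, take $p=3$ and $\NN=\Sph^2$. The norm
of the class with Hopf invariant $d$ is comparable to $|d|^{3/4}$ \cite{Riv}.
Hence, for every $n\ge4$, a map in $W^{1,3}(B^n,\Sph^2)$ is weakly approximable
if and only if its singular set bounds a rectifiable $(n-3)$-chain whose integer
multiplicity $d$ satisfies $\int|d|^{3/4}\dd\HH^{n-3}<+\infty$. Thus the
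obstruction from branched transport discovered in \cite{B20} is the only one.

In the setting of \cite{CO}, Theorem~\ref{th:main} improves \eqref{COest} as
follows.

\begin{corollary}\label{cor:flat}
 Let $p\ge2$, $n=p+1$, and assume \eqref{H}. A map $u\in W^{1,p}(\Omega,\NN)$
 lies in $\Hw(\Omega,\NN)$ if and only if $\Sing(u)$ is a flat chain. In this
 case
 \[
  \F_\Omega(\Sing(u))\le\Db(u)-D_p(u)
  \le\max\{1,\diam\Omega\}\,\F_\Omega(\Sing(u)),
 \]
 and $\Db(u)-D_p(u)$ is also comparable to $\overline\F_\Omega(\Sing(u))$.
\end{corollary}

The main difficulty lies in the lower bound for $\Db$. We start from an idea of
\cite[Section~4.2]{CO}, itself based on \cite{Luck}: comparing $u$ with a smooth
approximation on a $p$-cell produces an element of $\pi_p(\NN)$. Instead of
working on a fixed grid, we pass to the limit on simplices of all sizes and
obtain a measurable cochain. The central result, Theorem~\ref{th:rect}, states
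that this cochain is the intersection index with a rectifiable chain. Its proof
combines a blow-up argument with the Besicovitch--Federer projection theorem,
whose use for such purposes goes back to \cite{FF}. When \eqref{H} fails, the
coefficient group may lack compactness. We then take the limit in a larger
group, and return to $\pi_p(\NN)$ afterwards.

For the upper bound we iterate two classical constructions: the opening of
maps \cite{BL,BPVS15} and the insertion of dipoles \cite{BCL,B90}. The
iteration converges strongly to a map that satisfies the criterion of Hang and
Lin \cite{HL} for strong approximability. The estimate \eqref{COest} is not
used.

\paragraph{Further questions.}
We do not treat the case $p=1$, which is allowed in \cite{CO}. There, under
\eqref{H}, the singular set is already known to be flat \cite{PR,CO19}, but the
cost of a bubble depends on its base point, so a different formula is needed.
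We do not know whether $\LL(u)$ is attained without the hypothesis of (iii).
Nor do we determine the targets for which every map has a connection.

\paragraph{Plan of the paper.}
Section~\ref{s:chains} contains the geometric measure theory, including the
rectifiability theorem. In Section~\ref{s:maps} we define the singular set and
its connections. The lower and upper bounds for $\Db$ are proved in
Sections~\ref{s:lower} and~\ref{s:upper}. Section~\ref{s:proofs} completes the
proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:flat}.

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Rectifiable chains and measurable cochains}\label{s:chains}

We set $k:=n-p$ and denote by $\omega_k$ the volume of the unit ball of $\R^k$.
In this section $U\subseteq\R^n$ is a bounded open set and $\GG$ is a local
system of countable normed Abelian groups on $U$. This means that $\GG$ is
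locally a fixed normed group, with isometric transition maps. We assume that
$|\sigma|\ge\alpha>0$ for all $\sigma\ne0$. Over a convex set, or along a map
defined on a convex set, $\GG$ is constant, and we treat it as a single group.
Under \eqref{H}, only constant systems will occur.

A \emph{cell} is an oriented compact convex polytope. Cells in $\R^n$ are
identified with their inclusion maps. A simplex is \emph{rational} if its
vertices lie in $\mathbb Q^n$. Whenever a translate $y+\gamma$ of a map
appears, we only consider those $y$ for which its image lies in $U$.

\subsection{Rectifiable chains}

A \emph{chain} $T=(E,\xi,\theta)$ consists of a countably $k$-rectifiable Borel
set $E\subseteq U$, a Borel orientation $\xi$ and a Borel multiplicity
$\theta(x)\in\GG_x$, such that $\|T\|:=|\theta|\HH^k\mres E$ is finite. We
identify $(\xi,\theta)$ with $(-\xi,-\theta)$ and disregard $\|T\|$-null sets.
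With pointwise addition and the norm $\M(T):=\|T\|(U)$, chains form a complete
group. Cover $E$ by $C^1$-submanifolds, up to a null set, and apply the density
and Lebesgue point theorems. At $\HH^k$-a.e.\ $x\in E$, this gives an oriented
$C^1$-submanifold $\Gamma\ni x$, with orientation $\xi(x)$ at $x$, such that
\begin{equation}\label{leb}
 \big\|T-\theta(x)\cur\Gamma\big\|(B_r(x))=o(r^k)\qquad\text{as }r\to0.
\end{equation}
A chain is \emph{elementary} if it is a finite sum $\sum_i\sigma_iR_i$, where
$R_i$ is an integral current with compact support in a ball $B_i\subseteq U$ and
$\sigma_i$ is a section of $\GG$ over $B_i$. By \eqref{leb} and the Besicovitch
covering theorem, finite sums of small, disjoint $C^1$-discs with constant
multiplicities are dense in mass. Hence so are elementary chains.

\paragraph{Intersection index.}
Let $F$ be a $p$-cell and $\gamma\colon F\to\R^n$ a Lipschitz map. We put
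\[
 T\cdot\gamma:=\sum_{s\in\gamma^{-1}(E)}\eps(s)\,\theta(\gamma(s)),
\]
where $\eps(s)$ is the sign of
$-\xi\wedge\partial_1\gamma\wedge\dots\wedge\partial_p\gamma$. With this
convention, when $k=1$, a segment that enters a cube counts positively on its
boundary. Apply the area formula to the map $(s,x)\mapsto x-\gamma(s)$ on
$F\times E$. It shows that $T\cdot(y+\gamma)$ is a well-defined finite sum for
a.e.\ $y$, and that
\begin{equation}\label{area}
 \int_A|T\cdot(y+\gamma)|\dd y\le\operatorname{vol}_p(\gamma)\,\|T\|(A+\gamma(F))
\end{equation}
for all compact sets $A$. Here $\operatorname{vol}_p(\gamma)$ is the integral of
the Jacobian of $\gamma$.

If $\gamma$ is defined on a $(p+1)$-cell $K$, we write $T\cdot\partial\gamma$
for the sum of the indices over the faces of $K$. For an integral $k$-current
$R$ with compact support we have
\begin{equation}\label{stokes}
 R\cdot\partial(y+\gamma)=\pm(\partial R)\cdot(y+\gamma)\ \text{ a.e.},\qquad
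 \int|R\cdot\partial(y+\gamma)|\dd y\le\operatorname{vol}_{p+1}(\gamma)\,\M(\partial R).
\end{equation}
The index of $\partial R$ is defined as above, and the sign depends only on $n$
and $p$. Indeed, the push-forward of $\cur K\times R$ under
$(s,x)\mapsto x-\gamma(s)$ is an $(n+1)$-current in $\R^n$, so it vanishes
together with its boundary. Up to signs, the two sides of the first identity
are the multiplicities of the two terms of this boundary.

We write $\partial T=\partial T'$ if
$T\cdot\partial(y+\gamma)=T'\cdot\partial(y+\gamma)$ for every Lipschitz map
$\gamma$ on a $(p+1)$-cell and a.e.\ $y$. By \eqref{stokes}, this holds for
elementary chains that have the same boundary in the usual sense.

\begin{lemma}\label{l:index}
 Let $T$ be a chain.
 \begin{enumerate}[label=(\roman*)]
  \item If $\gamma_i\to\gamma$ uniformly on a $p$-cell, with bounded Lipschitz
  constants, then $T\cdot(y+\gamma_i)\to T\cdot(y+\gamma)$ locally in measure.
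  \item As $r\to0$ we have $|\{y\colon T\cdot\partial(y+\Sigma)\ne0\}|=o(r^p)$,
  uniformly over the $(p+1)$-simplices $\Sigma$ with $\diam\Sigma\le r$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 By \eqref{area}, the bound $|\sigma|\ge\alpha$ and density, we may assume that
 $T$ is elementary. Then (ii) follows from \eqref{stokes}. For (i), apply
 \eqref{stokes} to the affine homotopy between $\gamma_i$ and $\gamma$, and
 \eqref{area} to its lateral faces.
\end{proof}

\paragraph{Projections onto a grid.}
Consider the cubical grid with vertices $y+h\Z^n$. For each of its $p$-cells
$F$, orient the dual $k$-cell $F^*$ so that $\cur{F^*}\cdot F=1$. For a.e.\ $y$
we define
\[
 \Pi T:=\sum_F(T\cdot F)\cur{F^*},
\]
where the sum runs over the $p$-cells in $U$ at distance more than $nh$ from
$\partial U$. Outside a $Ch$-neighbourhood of $\partial U$, duality gives
\begin{equation}\label{dual}
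 \partial\Pi T=\sum_K\pm(T\cdot\partial K)\cur{K^*},
\end{equation}
the sum running over the $(p+1)$-cells. We need the following form of the
deformation theorem; compare \cite{FF,W99}.

\begin{lemma}\label{l:grid}
 Let $Q$ be a chain, let $R_1,\dots,R_I$ be integral $k$-currents with compact
 supports in balls $B_i\subseteq U$, and let $\delta>0$. There are grids of
 arbitrarily small size such that $\M(\Pi Q)\le C_n\M(Q)$ and
 $\partial(\Pi R_i-R_i)=\partial R_i'$, where $R_i'$ is an integral current with
 compact support in $B_i$ and $\M(R_i')\le\delta$. For each size, a given null
 set of offsets $y$ can be avoided.
\end{lemma}
\begin{proof}
 Let $y$ be uniformly distributed in $[0,h]^n$. By \eqref{area},
 \eqref{stokes} and \eqref{dual}, the means of $\M(\Pi Q)$, $\M(\Pi R_i)$ and
 $\M(\partial\Pi R_i)$ are at most $C_n$ times $\M(Q)$, $\M(R_i)$ and
 $\M(\partial R_i)$ respectively.

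 Take a test form $\phi\dd x_J$, where $x_J$ is a group of $k$ coordinates. For
 $z\in\R^k$, let $\psi(z)$ be the sum of $\phi$ over the points where $R_i$
 meets the plane $\{x_J=z\}$, counted with signed multiplicity. By the area
 formula, $\psi\in L^1(\R^k)$ and $\int\psi=\langle R_i,\phi\dd x_J\rangle$.
 The number $\langle\Pi R_i,\phi\dd x_J\rangle$ differs from
 $h^k\sum_{z\in y_J+h\Z^k}\psi(z)$ by an error whose mean absolute value is
 $O(h)$. These Riemann sums converge in mean to $\int\psi$, as one sees by
 approximating $\psi$ in $L^1$ by continuous functions.

 By Markov's inequality, we can therefore choose a sequence of grids with
 $h\to0$ along which $\M(\Pi Q)\le C_n\M(Q)$, the masses of $\Pi R_i$ and
 $\partial\Pi R_i$ are bounded, and $\Pi R_i\to R_i$ weakly. By the compactness
 theorem \cite[4.2.17]{Fed}, the convergence holds in the integral flat norm of
 a closed ball in $B_i$. This gives the currents $R_i'$.
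\end{proof}

\subsection{A rectifiability theorem for cochains}

Let $\mu$ be a finite Radon measure on $U$. A \emph{cochain dominated by $\mu$}
is a $\GG$-valued function $c$ of oriented $p$-simplices. For every rational
$p$-simplex $F$, we require $c(y+F)$ to be defined for a.e.\ $y$, to be
measurable in $y$, and to satisfy the following conditions.
\begin{enumerate}[label=(C\arabic*)]
 \item For a.e.\ $y$, $c(y+F)$ changes sign with the orientation of $F$ and is
 additive under subdivision of $F$ into rational simplices.
 \item $\int_A|c(y+F)|\dd y\le\HH^p(F)\,\mu(A+F)$ for all compact sets $A$.
\end{enumerate}
By (C1), $c(y+P)$ makes sense for rational polyhedral $p$-chains $P$ with integer
coefficients, whenever $y+P$ lies in a convex subset of $U$. By \eqref{area}, the
index of a chain $T$ is a cochain dominated by $\|T\|$.

If $A$ is compact, $A+F+\overline B_\lambda\subseteq U$ and $|v|<\lambda$, then
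\begin{equation}\label{transl}
 \begin{split}
 |\{y\in A\colon c(y+v+F)\ne c(y+F)\}|
 &\le\frac{\lambda}{\alpha}\,\HH^{p-1}(\partial F)\,
   \mu(A+\partial F+\overline B_\lambda)\\
 &\quad+(p+1)\sup_\Sigma|\{y\in A\colon c(y+\partial\Sigma)\ne0\}|,
 \end{split}
\end{equation}
where $\Sigma$ runs over the rational $(p+1)$-simplices in
$F+\overline B_\lambda$. To see this, suppose first that $v$ is rational and
not parallel to $F$. Divide the prism $F+[0,v]$ into $p+1$ simplices and apply
(C2) to its lateral faces. The general case follows because translations are
continuous in measure.

The set where $\limsup_{r\to0}r^{-k}\mu(B_r(x))>0$ has $\sigma$-finite
$\HH^k$-measure \cite[2.10.19]{Fed}. We split it into disjoint Borel sets $E$
and $Z$, with $E$ countably $k$-rectifiable and $Z$ purely $k$-unrectifiable. By
the Besicovitch--Federer theorem \cite[3.3.13]{Fed}, the projection of $Z$ on
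almost every $k$-plane is $\HH^k$-null. Hence, after almost any rotation of the
coordinates,
\begin{equation}\label{adapted}
 |Z+V|=0\quad\text{for every $p$-plane $V$ spanned by rational vectors.}
\end{equation}

\begin{theorem}\label{th:rect}
 Assume \eqref{adapted}, and let $c$ be a cochain dominated by $\mu$. Suppose
 that there is a non-negative $g\in L^1(U)$ such that
 \begin{equation}\label{C3}
  |\{y\in A\colon c(y+\partial\Sigma)\ne0\}|
  \le d^p\int_{(A+\Sigma)\cap\{g\ge d^{-p}\}}g\dd x
 \end{equation}
 for all $d>0$, all rational $(p+1)$-simplices $\Sigma$ with $\diam\Sigma\le d$,
 and all compact sets $A$. Then there is a chain $T$ with $\|T\|\le\mu$ such
 that $c(y+F)=T\cdot(y+F)$ for every rational $p$-simplex $F$ and a.e.\ $y$.
\end{theorem}
\begin{proof}
 In this proof, $r$ tends to $0$ through the numbers $2^{-m}$, $m\in\mathbb N$.
 For functions of $y$, we write $a_r\approx b_r$ on $A$ if
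 $|\{y\in A\colon a_r(y)\ne b_r(y)\}|\to0$. Moving an $\HH^k$-null set from $E$
 to $Z$ does not affect \eqref{adapted}, and we do so freely.

 \step1{rescaling}
 For $x\in U$, put $c_r(y+F):=c(x+ry+rF)$. This is a cochain dominated by
 $\mu_r:=r^{-k}\mu(x+r\,\cdot\,)$. Fix a Borel orientation $\xi$ of $E$.
 Differentiating $\mu$ and $g\dd x$ along $C^1$-submanifolds that cover $E$, we
 may assume that at each $x\in E$
 \begin{equation}\label{tangent}
  \mu_r\rightharpoonup^*\Theta(x)\,\HH^k\mres W,\qquad
  r^{-k}\int_{B_r(x)}g\to0.
 \end{equation}
 Here $W$ is the tangent plane of $E$ at $x$, oriented by $\xi(x)$, and $\Theta$
 is a finite function with $\Theta\HH^k\mres E\le\mu$. Fix $x\in E$. From (C2),
 \eqref{C3} and \eqref{tangent} we obtain, for compact sets $A$:
 \begin{enumerate}[label=(\alph*)]
  \item $c_r(y+F)\approx0$ on $A$, if $(A+F)\cap W=\varnothing$;
  \item $c_r(y+\partial\Sigma)\approx0$ on $A$, uniformly over the rational
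  simplices $\Sigma$ in a bounded set.
 \end{enumerate}

 \step2{the multiplicity}
 We claim that there is $\theta(x)\in\GG_x$ such that, for every rational $F$,
 \begin{equation}\label{blowup}
  c_r(y+F)\approx\big(\cur W\cdot(y+F)\big)\,\theta(x)
  \qquad\text{on bounded sets.}
 \end{equation}
 Choose a rational $p$-simplex $F_0$ that crosses $W$ transversally at an
 interior point, with index $1$. Choose $\lambda>0$ so that
 $\partial F_0+\overline B_{3\lambda}$ misses $W$. By \eqref{transl},
 \eqref{tangent} and (b), we have $c_r(y+v+F_0)\approx c_r(y+F_0)$ on
 $B_\lambda$, uniformly for $|v|<2\lambda$. By Fubini's theorem, there are
 constants $\theta_r$ with $c_r(y+F_0)\approx\theta_r$ on $B_\lambda$.

 Now let $F$ be rational, let $y_0$ be such that $y_0+\partial F$ misses $W$,
 and let $\ell:=\cur W\cdot(y_0+F)$. Write $y_0=y_1+q$ with $y_1\in B_\lambda$
 and $q\in\mathbb Q^n$. The cycle $\partial(q+F)-\ell\,\partial F_0$ has linking
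 number zero with $W-y_1$. The complement of this plane has the homotopy type of
 $\Sph^{p-1}$, so the cycle bounds a polyhedral chain $P$ in the complement. We
 may take $P$ rational, by moving its remaining vertices slightly. Taking a cone,
 we find a rational $(p+1)$-chain $P'$ with
 \[
  (q+F)-\ell F_0=P+\partial P'.
 \]
 By (a) and (b), $c_r(y+F)\approx\ell\theta_r$ on a neighbourhood of $y_0$. The
 excluded points $y_0$ form a null set, so \eqref{blowup} holds with $\theta_r$
 in place of $\theta(x)$.

 Apply this to $F=2F_0$. Since $c_{2r}(y+F_0)=c_r(2y+2F_0)$, we find
 $\theta_{2r}=\theta_r$ for all small $r$. This proves the claim. For a given
 value of $\theta(x)$, \eqref{blowup} is a Borel condition on $x$, so $\theta$
 is a Borel function.

 \step3{the mass bound}
 Let $A:=(W\cap\overline B_1)-F_0$. Then $\cur W\cdot(y+F_0)=1$ a.e.\ on $A$,
 and $W\cap(A+F_0)=W\cap\overline B_1$. Moreover,
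 $|A|=\kappa\,\omega_k\HH^p(F_0)$, where $\kappa\to1$ as the direction of $F_0$
 approaches $W^\perp$. Letting $r\to0$ in (C2) for $c_r$, we get
 \[
  |\theta(x)|\,\kappa\,\omega_k\HH^p(F_0)\le\HH^p(F_0)\,\Theta(x)\,\omega_k.
 \]
 By \eqref{blowup}, $\theta(x)$ does not depend on $F_0$. Hence
 $|\theta|\le\Theta$, and $T:=(E,\xi,\theta)$ is a chain with $\|T\|\le\mu$.

 \step4{the remainder vanishes}
 The cochain $c'(y+F):=c(y+F)-T\cdot(y+F)$ is dominated by $2\mu$. By
 \eqref{leb} and \eqref{area}, the index of $T$ also satisfies \eqref{blowup}
 at $\HH^k$-a.e.\ $x\in E$. Outside $E\cup Z$ we have $\mu_r\rightharpoonup^*0$.
 After enlarging $Z$ by an $\HH^k$-null set, we therefore have
 \begin{equation}\label{zeroblow}
  c'(x+ry+rF)\approx0\ \text{ on bounded sets, for every }x\in U\setminus Z.
 \end{equation}
 Fix a rational $F$ and a compact set $A\subseteq U$. We claim that
 \begin{equation}\label{smallo}
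  N_r:=\{y\in A\colon c'(y+rF)\ne0\}\quad\text{satisfies}\quad|N_r|=o(r^p).
 \end{equation}
 Let $0<\lambda<1$. Let $Y_r$ be the set of $y\in N_r\setminus(Z-rF)$ such that
 $c'(y+v+rF)\ne0$ for at least half of the points $v\in B_{\lambda r}$. The set
 $Z-rF$ is null, by \eqref{adapted}. Average \eqref{transl}, written for $c'$
 and $rF$, over $v\in B_{\lambda r}$. The last term is $o(r^p)$, by \eqref{C3}
 and Lemma~\ref{l:index}(ii). Hence
 \[
  |N_r\setminus Y_r|\le C\lambda r^p+o(r^p),
 \]
 with $C$ independent of $\lambda$. On the other hand, $Y_r+rF$ is contained in
 the Borel set
 \[
  X_r:=\Big\{x\in(A+rF)\setminus Z\colon
  |\{y\in B_1-F\colon c'(x+ry+rF)\ne0\}|\ge\tfrac12|B_\lambda|\Big\}.
 \]
 By \eqref{zeroblow}, each point belongs to only finitely many of the sets
 $X_r$, so $\mu(X_r)\to0$. Condition (C2) and inner regularity give
 $\alpha|Y_r|\le2r^p\HH^p(F)\mu(X_r)=o(r^p)$. As $\lambda$ is arbitrary,
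 \eqref{smallo} follows.

 Finally, the Freudenthal subdivision cuts $F$ into $r^{-p}$ rational simplices.
 Each has the form $q+rF'$, where $q\in F$ and $F'$ belongs to a finite family
 that does not depend on $r$. If $c'(y+F)\ne0$, then $c'$ is non-zero on one of
 the translated pieces. For $y$ in a compact set, \eqref{smallo} shows that this
 happens on a set of measure at most $r^{-p}o(r^p)$. Hence $c'(y+F)=0$ for
 a.e.\ $y$.
\end{proof}

\section{Manifold-valued maps and their singular set}\label{s:maps}

\subsection{Homotopy classes}

\paragraph{The coefficients.}
Let $\widetilde\NN$ be the universal cover of $\NN$ and let
$\G:=\pi_p(\widetilde\NN)$. This group is countable and needs no base point. A
choice of a point above $z\in\NN$ identifies it with $\pi_p(\NN,z)$. The function
\eqref{norm} is invariant under deck transformations, and
$|\sigma|\ge\alpha>0$ for $\sigma\ne0$ because maps with small energy are
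null-homotopic \cite{W86,BN}. We shall also use the following fact.
\begin{enumerate}[label=(N)]
 \item For each $\delta>0$, every $\sigma\in\pi_p(\NN,z)$ is represented by a
 Lipschitz map $b\colon\R^p\to\NN$ with $b=z$ outside the unit ball and
 $\int|\nabla b|^p\le|\sigma|+\delta$.
\end{enumerate}
The proof is as in \cite[Section~3.2]{CO}. Make an almost optimal map constant
near a point, and transfer it conformally to $\R^p$ so that it is constant
outside $B_1$. Join the constant to $z$ along a path in the required homotopy
class, parametrised by $\log|x|/\log R$ on $B_R\setminus B_1$. This costs
$O((\log R)^{1-p})$, and it remains to rescale. Property (N) implies that
$|\cdot|$ is subadditive, hence a norm on $\G$.

Let $u\in W^{1,p}(U,\NN)$. Since $p\ge2$, on each ball in $U$ the map $u$ has a
$W^{1,p}$-lifting $\tilde u$ to $\widetilde\NN$, which is unique up to deck
transformations \cite{BC}. Let $\GG_x$ be the set of pairs formed by the germ of
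a lifting at $x$ and an element of $\G$, modulo the diagonal action of the deck
group. This defines a local system $\GG$ as in Section~\ref{s:chains}. It is
canonically constant under \eqref{H}. Chains associated with $u$ have their
coefficients in $\GG$.

\paragraph{Generic restrictions.}
Let $X$ be a finite complex of convex cells, with skeleta $X^i$, and let
$f\colon X\to\R^n$ be Lipschitz. We use the following standard facts; see
\cite{W86,BN} and \cite[Sections~3 and~4]{HL}.
\begin{enumerate}[label=(S\arabic*)]
 \item For a.e.\ $y$, the map $u\circ(y+f)$ is of class $W^{1,p}$ on every cell,
 with compatible traces, and is thus continuous on $X^{p-1}$. Suppose that
 $u_i\to u$ in $W^{1,p}$, and that $f_i\to f$ in $W^{1,p}$ on every cell with
 bounded Lipschitz constants. Then, along a subsequence and for a.e.\ $y$,
 $u_i\circ(y+f_i)\to u\circ(y+f)$ in $W^{1,p}$ on every cell.
 \item A map with this regularity determines a class of continuous maps
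 $X^p\to\NN$, up to homotopy relative to $X^{p-1}$. If a sequence of such maps
 converges in $W^{1,p}$ on every cell, its terms are eventually homotopic to the
 limit on $X^p$, by homotopies that are uniformly small on $X^{p-1}$.
\end{enumerate}
We may therefore use obstruction theory \cite[Part~III]{Steen}. For a.e.\ $y$,
the liftings of $u$ identify its local coefficients with $\GG$. If two maps
$w,w'$ agree on $X^{p-1}$, or are joined there by a given homotopy, they have a
difference class $d(w,w';F)$ on each $p$-cell $F$. It is the class of the induced
map on $\partial(F\times[0,1])$. It is additive under subdivision, and we choose
its sign so that
\begin{equation}\label{cobound}
 \sum_{F\subseteq\partial K}d(w,w';F)=[w_{|\partial K}]-[w'_{|\partial K}]
\end{equation}
for $(p+1)$-cells $K$. Given $w$, any family of difference classes is realised
by a map $w'$, which is unique up to homotopy.

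\subsection{The singular set and its connections}

For a Lipschitz map $\gamma$ on a $(p+1)$-cell $K$ and a.e.\ $y$, let
$\Sing(u)(y+\gamma)\in\GG$ be the class of $u\circ(y+\gamma)$ on $\partial K$.
This quantity is additive under subdivision of $K$. Testing a Sobolev map on
generic Lipschitz cells in this way follows \cite{HL,BPVS25}.

There is $C=C(n,p,\NN)$ such that $g:=C|\nabla u|^p$ satisfies
\begin{equation}\label{Ssmall}
 |\{y\in A\colon\Sing(u)(y+\Sigma)\ne0\}|
 \le d^p\int_{(A+\Sigma)\cap\{g\ge d^{-p}\}}g\dd x
\end{equation}
for all $(p+1)$-simplices with $\diam\Sigma\le d$. Indeed, let $\gamma$ be an
affine map from a fixed simplex $\Sigma_0$ onto $\Sigma$. If
$\Sing(u)(y+\Sigma)\ne0$, the energy of $u\circ(y+\gamma)$ on $\partial\Sigma_0$
is bounded from below. For $C$ large, the mean of $d^pg\circ(y+\gamma)$ on
$\partial\Sigma_0$ is then at least $2$. It remains at least $1$ if we discard
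the points where $d^pg<1$. Integrating over $y$ gives \eqref{Ssmall}.

Let $T$ be a chain and $f\colon X\to\R^n$ as above. For a.e.\ $y$, the
\emph{corrected map} $w_T(y+f)\colon X^p\to\NN$ is defined, up to homotopy, by
requiring that it agree with $u\circ(y+f)$ on $X^{p-1}$ and that
\[
 d\big(u\circ(y+f),w_T(y+f);F\big)=T\cdot(y+f_{|F})
 \qquad\text{for every $p$-cell }F.
\]

\begin{definition}\label{def:conn}
 We write $\partial T=\Sing(u)$ if
 $T\cdot\partial(y+\gamma)=\Sing(u)(y+\gamma)$ for every Lipschitz map $\gamma$
 on a $(p+1)$-cell and a.e.\ $y$. We say that $T$ is a \emph{connection} for $u$
 if, for every finite complex $X$, every Lipschitz map $f$ on $X$ and a.e.\ $y$,
 the map $w_T(y+f)$ extends continuously to $X$.
\end{definition}

By \eqref{cobound}, $\partial T=\Sing(u)$ means exactly that the corrected maps
extend to $X^{p+1}$. In particular, it holds for every connection. In both
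definitions it suffices to consider $f$ with values in the domain and $y$ near
$0$, since $f$ can be replaced by its translates.

\begin{lemma}\label{l:simplices}
 If $T\cdot\partial(y+\Sigma)=\Sing(u)(y+\Sigma)$ for every rational
 $(p+1)$-simplex $\Sigma$ and a.e.\ $y$, then $\partial T=\Sing(u)$. Moreover,
 $\partial T=\Sing(u)$ holds as soon as it holds near each point. Both
 statements remain true if $T$ has coefficients in a larger system than $\GG$.
\end{lemma}
\begin{proof}
 By additivity, the identity holds for piecewise affine maps whose pieces are
 non-degenerate rational simplices. Any Lipschitz map $\gamma$ on a $(p+1)$-cell
 is a limit of such maps in the sense of (S1). To see this, approximate it face
 by face, in order of increasing dimension, and then perturb the vertices. We
 pass to the limit by Lemma~\ref{l:index}(i), (S1) and (S2). Locality follows by
 subdivision.
\end{proof}

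We now take $U=\Omega$. Let $\Psi_t$ be the flow of a smooth vector field that
is transversal to $\partial\Omega$ and points inwards, so that
$\Psi_t(\overline\Omega)\subseteq\Omega$ for $t>0$. Let
$\iota\colon X_0\to\Omega$ be the inclusion of a finite complex of rational
$n$-simplices that contains $\Psi_1(\overline\Omega)$. Fix $\delta_0>0$ with
$X_0+\overline B_{\delta_0}\subseteq\Omega$.

\begin{lemma}\label{l:global}
 Suppose that $\partial T=\Sing(u)$ in $\Omega$.
 \begin{enumerate}[label=(\roman*)]
  \item For $f\colon X\to\Omega$, the homotopy class of $w_T(y+f)$ is the same
  for a.e.\ small $y$, and it depends only on the homotopy class of $f$.
  \item If $w_T(y+\iota)$ extends to $X_0$ for a set of $y\in B_{\delta_0}$ of
  positive measure, then $T$ is a connection.
  \item If $\Omega$ is homotopy equivalent to a complex of dimension at most
  $p+1$, then $T$ is a connection.
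 \end{enumerate}
\end{lemma}
\begin{proof}
 (i) Let $H$ be a Lipschitz homotopy from $f_0$ to $f_1$ whose image has
 distance more than $\delta$ from $\partial\Omega$. For $v\in\R^n$, consider the
 map $H(x,t)+tv$ on the $(p+1)$-dimensional complex $X^p\times[0,1]$. Its
 corrected maps extend to the whole complex. Hence $w_T(y+f_0)$ and
 $w_T(y+v+f_1)$ are homotopic for a.e.\ $y$ with $y,y+v\in B_\delta$. We
 conclude by Fubini's theorem.

 (ii) By the proof of (i), $w_T(y+\iota)$ extends for a.e.\ $y\in B_{\delta_0}$.
 Any $f\colon X\to\Omega$ is homotopic to $\Psi_1\circ f$, and thus to
 $\iota\circ f'$ for some $f'\colon X\to X_0$ that is simplicial on a
 subdivision of $X$. By additivity, $w_T(y+\iota\circ f')$ is represented by
 $w_T(y+\iota)\circ f'$, which extends to $X$. Now apply (i).

 (iii) By cellular approximation, $f'$ can now be chosen with values in
 $X_0^{p+1}$. The map $w_T(y+\iota)$ extends to this skeleton, so the same
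 argument applies.
\end{proof}

The last ingredient is the criterion of Hang and Lin
\cite[Section~6, in particular Remark~6.1]{HL}; see \cite{BPVS25} for a detailed
treatment. It states that, for a closed manifold $M$, a map in $W^{1,p}(M,\NN)$
is a strong limit of smooth maps if the homotopy class of its restriction to
generic $p$-skeleta extends to $M$. Here ``generic'' refers to almost every
member of a family $h_\zeta$ of perturbations of a Lipschitz cell decomposition.
Along such a family, convergence in $W^{1,p}(M)$ implies convergence on the cells
of $h_\zeta$ for a.e.\ $\zeta$, up to a subsequence. We use the criterion in the
following form.

\begin{prop}\label{p:HL}
 If $0$ is a connection for $u$, then $u\in\Hs(\Omega,\NN)$.
\end{prop}
\begin{proof}
 Fix $t>0$ and a smooth domain $\Omega_1$ with
 $\Psi_t(\overline\Omega)\subseteq\Omega_1\Subset\Omega$. Let $M$ be the double
 of $\overline\Omega_1$ and $\varrho\colon M\to\overline\Omega_1$ the folding
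 map. Given a family $h_\zeta$, Fubini's theorem provides $y_i\to0$ such that
 the class of $u\circ(y_i+\varrho\circ h_\zeta)$ on the $p$-skeleton extends,
 for all $i$ and a.e.\ $\zeta$. Since $u\circ(y_i+\varrho)\to u\circ\varrho$ in
 $W^{1,p}(M)$, (S2) shows that $u\circ\varrho$ satisfies the criterion. Thus $u$
 is a strong limit of smooth maps on $\Omega_1$, and
 $u\circ\Psi_t\in\Hs(\Omega,\NN)$. Finally, $u\circ\Psi_t\to u$ in
 $W^{1,p}(\Omega)$ as $t\to0$.
\end{proof}

\section{Connections generated by weakly convergent sequences}\label{s:lower}

This section is devoted to the lower bound for the relaxed energy.

\begin{prop}\label{p:lower}
 Let $\varphi_j\in C^\infty(\overline\Omega,\NN)$ have bounded energies, with
 $\varphi_j\to u$ in $L^p$ and $|\nabla\varphi_j|^p\dd x\rightharpoonup^*\mu$ in
 $\Omega$. Then $D_p(u)+\LL(u)\le\mu(\Omega)$. If the bounded subsets of $\G$ are
 finite, then $u$ has a connection $T$ with $|\nabla u|^p\dd x+\|T\|\le\mu$.
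\end{prop}

By a bi-Lipschitz reflection across $\partial\Omega$, we extend all the maps to
a bounded open set $U\Supset\Omega$. The $\varphi_j$ are then Lipschitz, have
bounded energies and converge to $u$ in $L^p(U)$. Along a subsequence,
$|\nabla\varphi_j|^p\dd x$ converges in $U$ to an extension of $\mu$, which we
still call $\mu$. We rotate the coordinates so that \eqref{adapted} holds, and
choose $X_0$ afterwards.

\subsection{The bubbling cochain}

We say that a property of $y$ and $j$ holds \emph{asymptotically} if, on compact
sets of admissible $y$, it fails on a set whose measure tends to $0$ as
$j\to\infty$.

Let $F$ be a $p$-simplex. On its $(p-1)$-dimensional faces we have
$\|v\|_{L^\infty}\le C\|v\|_{W^{1,p}}^{1-1/p}\|v\|_{L^p}^{1/p}$. By H\"older's
inequality and Fubini's theorem,
\begin{equation}\label{unif}
 \delta_j^p:=\int\|\varphi_j-u\|_{L^\infty(y+\partial F)}^p\dd y\to0.
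\end{equation}
Asymptotically, therefore, the affine homotopy between $u$ and $\varphi_j$ on
$y+\partial F$ stays in a fixed tubular neighbourhood of $\NN$. We project it
onto $\NN$ and set
\[
 c_j(y+F):=d(u,\varphi_j;y+F).
\]
For the remaining $y$ we set $c_j(y+F):=0$.

\begin{lemma}\label{l:cj}
 Given a $p$-simplex $F$, a subdivision of $F$ into simplices $F_i$, a
 $(p+1)$-simplex $\Sigma$ and $\eps\in(0,1)$, the following hold asymptotically:
 \begin{enumerate}[label=(\roman*)]
  \item $c_j(y+F)=\sum_ic_j(y+F_i)$;
  \item $c_j(y+\partial\Sigma)=\Sing(u)(y+\Sigma)$;
  \item $(1-\eps)|c_j(y+F)|\le\int_{y+F}|\nabla\varphi_j|^p\dd\HH^p$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Statement (i) is the additivity of difference classes. Statement (ii) is
 \eqref{cobound}, because $\varphi_j$ is continuous on $y+\Sigma$.

 For (iii), assume that $0$ is interior to $F$ in its plane $V$, and let $\rho$
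 be the gauge function of $F$. Let $\lambda:=\delta_j+1/j$. Define a map on $V$
 as $\varphi_j(y+x)$ for $\rho(x)\le1$, as
 $u\big(y+(1+\lambda)x/\rho(x)^2\big)$ for $\rho(x)\ge1+\lambda$, and by the
 projected affine homotopy in between. Through the stereographic projection,
 this map represents $\pm c_j(y+F)$. The inversion $x\mapsto x/\rho(x)^2$ has
 bounded distortion. The energy in the intermediate layer is at most
 \[
  C\lambda\int_{y+\partial F}\big(|\nabla u|^p+|\nabla\varphi_j|^p\big)\dd\HH^{p-1}
  +C\lambda^{1-p}\|\varphi_j-u\|^p_{L^\infty(y+\partial F)}=:e_j(y),
 \]
 and $e_j\to0$ in $L^1$ by \eqref{unif}. Hence
 \begin{equation}\label{rough}
  |c_j(y+F)|\le\int_{y+F}|\nabla\varphi_j|^p\dd\HH^p
  +C_F\int_{y+F}|\nabla u|^p\dd\HH^p+e_j(y),
 \end{equation}
 where $C_F$ is invariant under translations and dilations of $F$.

 To remove the middle term, take a Freudenthal subdivision $(F_i)$ of $F$. The
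 constants $C_{F_i}$ are bounded independently of the mesh. If the mesh is fine
 enough, then $C_{F_i}\int_{y+F_i}|\nabla u|^p\le\eps\alpha/2$ for all $i$,
 outside a set of $y$ of arbitrarily small measure. For this fixed subdivision,
 all the terms $e_j$ are asymptotically less than $\eps\alpha/2$. Since
 $|c_j(y+F_i)|$ is either $0$ or at least $\alpha$, \eqref{rough} gives (iii)
 for each $F_i$, outside the exceptional sets. We sum over $i$ and use (i).
\end{proof}

Bounded sequences in $\G$ need not have constant subsequences. For this reason
we regard the sequences themselves as coefficients.

\begin{lemma}\label{l:compact}
 After passing to a subsequence, there is a countable group $\mathbb A$ of
 bounded sequences in $\G$ with the following properties. It contains the
 constant sequences and is invariant under deck transformations. For each
 $(\sigma_j)\in\mathbb A$ the norms $|\sigma_j|$ converge. For every rational $F$
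 and a.e.\ $y$, the sequence $(c_j(y+F))_j$ eventually agrees with an element of
 $\mathbb A$. If the bounded subsets of $\G$ are finite, all the sequences in
 $\mathbb A$ can be assumed to be eventually constant.
\end{lemma}
\begin{proof}
 Fix a rational $F$ and a closed cube $A$ with $A+F\subseteq U$. Choose a
 lifting of $u$ near $A+F$, so that $a_j(y):=c_j(y+F)$ takes values in $\G$. For
 small $v$ not parallel to $F$, apply Lemma~\ref{l:cj} to a triangulation of the
 prism $K_v:=F+[0,v]$. Its lateral faces have area $O(|v|)$, so
 \[
  \limsup_{j\to\infty}|\{y\in A\colon a_j(y+v)\ne a_j(y)\}|
  \le C|v|+|\{y\in A\colon\Sing(u)(y+K_v)\ne0\}|.
 \]
 The last term tends to $0$ with $v$, by (S1) and (S2) applied to the maps
 $(x,t)\mapsto x+tv$ on $F\times[0,1]$. Thus
 \[
  \beta(\delta):=\limsup_{j\to\infty}\fint_{B_\delta}
  |\{y\in A\colon a_j(y+v)\ne a_j(y)\}|\dd v\to0\qquad\text{as }\delta\to0.
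 \]
 For each dyadic subcube $Q$ of $A$, let $\sigma_{Q,j}$ be a value that $a_j$
 takes on a subset of $Q$ of maximal measure. Put
 $A_{Q,j}:=\{y\in A\colon a_j(y)=\sigma_{Q,j}\}$. The indicator function of
 $A_{Q,j}$ differs in $L^1$ from its average over balls of radius $\delta$ by at
 most $\beta(\delta)+C\delta+o(1)$. These functions are therefore relatively
 compact in $L^1$. Along a diagonal subsequence, they converge a.e.\ to the
 indicator function of a set $A_Q$, for every $Q$. By maximality,
 \[
  |Q\setminus A_{Q,j}|\le|Q|^{-1}\,|\{(y,y')\in Q\times Q\colon a_j(y)\ne a_j(y')\}|.
 \]
 Summing over the cubes of diameter $\delta$ gives
 $|A\setminus\bigcup_QA_Q|\le C\beta(\delta)$. So the sets $A_Q$ cover almost
 all of $A$. For a.e.\ $y\in A_Q$ we have $a_j(y)=\sigma_{Q,j}$ eventually. If
 $|A_Q|>0$, then $(\sigma_{Q,j})_j$ is bounded, by Lemma~\ref{l:cj}(iii).

 We repeat this for all rational $F$ and countably many cubes $A$ that cover the
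 admissible translations. Let $\mathbb A$ be generated by the resulting bounded
 sequences, their images under deck transformations, and the constants. This
 group is countable, so another diagonal extraction gives the remaining
 properties.
\end{proof}

Let $\widehat\G$ be the quotient of $\mathbb A$ by the sequences that vanish
eventually, with the norm $\lim_j|\sigma_j|$. It contains $\G$ isometrically,
and its non-zero elements have norm at least $\alpha$. As in
Section~\ref{s:maps}, it defines a local system $\widehat\GG\supseteq\GG$. Let
$c(y+F)\in\widehat\GG$ be the class of $(c_j(y+F))_j$.

By the Borel--Cantelli lemma, we may assume that for a.e.\ $y$ the conclusions
of Lemma~\ref{l:cj} hold eventually, for all rational data. Then $c$ satisfies
(C1) and $|c(y+F)|\le\liminf_j\int_{y+F}|\nabla\varphi_j|^p\dd\HH^p$. For compact
$A$, Fatou's lemma gives
\[
 \int_A|c(y+F)|\dd y\le\HH^p(F)\limsup_{j\to\infty}\int_{A+F}|\nabla\varphi_j|^p\dd x
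 \le\HH^p(F)\,\mu(A+F),
\]
which is (C2). Moreover $c(y+\partial\Sigma)=\Sing(u)(y+\Sigma)$, so \eqref{C3}
follows from \eqref{Ssmall}. By Theorem~\ref{th:rect} and
Lemma~\ref{l:simplices}, there is a $\widehat\GG$-chain $\widehat T$ in $U$ with
\begin{equation}\label{That}
 \|\widehat T\|\le\mu,\qquad\partial\widehat T=\Sing(u),\qquad
 \widehat T\cdot(y+F)=c(y+F)\ \text{ for rational $F$ and a.e.\ }y.
\end{equation}
Lower semicontinuity gives $|\nabla u|^p\dd x\le\mu$. Since $\|\widehat T\|$ is
singular with respect to the Lebesgue measure, we conclude that
\begin{equation}\label{measureineq}
 |\nabla u|^p\dd x+\|\widehat T\|\le\mu.
\end{equation}

\subsection{Proof of Proposition~\ref{p:lower}}

It remains to pass from $\widehat\GG$ to $\GG$. Let
$\widehat P=\sum_i\hat\sigma_iR_i$ be an elementary $\widehat\GG$-chain. We
choose representatives $(\sigma_{i,j})_j$ of its coefficients and call
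$P_j:=\sum_i\sigma_{i,j}R_i$ the $j$-th \emph{term} of $\widehat P$. This is a
$\GG$-chain. By dominated convergence, $\|P_j\|(A)\to\|\widehat P\|(A)$ for
every Borel set $A$.

\begin{lemma}\label{l:descent}
 Let $U''\Subset U'\subseteq U$ be open sets. Let $\widehat Y$ be a
 $\widehat\GG$-chain in $U'$ such that $\widehat Y\cdot\partial(y+\gamma)\in\GG$
 for all $\gamma$ and a.e.\ $y$. Let $\widehat P$ be elementary in $U'$, with
 $\M(\widehat Y-\widehat P)\le\eps$. Then, for all large $j$, there is a
 $\widehat\GG$-chain $\widehat Y'$ such that
 \[
  \M(\widehat Y')\le C_n\eps,\qquad
  \partial\widehat Y=\partial(P_j+\widehat Y')\quad\text{in }U''.
 \]
\end{lemma}
\begin{proof}
 Let $\widehat Q:=\widehat Y-\widehat P$. By Lemma~\ref{l:grid}, we can choose a
 fine grid such that $\M(\Pi\widehat Q)\le C_n\eps$,
 $\sum_i(2|\hat\sigma_i|+1)\M(R_i')\le\eps$, and $\widehat Y\cdot\partial K\in\GG$
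 for all its $(p+1)$-cells $K\subseteq U'$. The chain $\Pi\widehat Q$ is
 elementary; let $Q_j$ be its $j$-th term.

 By \eqref{dual}, the boundary of
 $\Pi\widehat Y=\sum_i\hat\sigma_i\Pi R_i+\Pi\widehat Q$ has coefficients in
 $\GG$ near $\overline{U''}$. These finitely many coefficients are thus
 represented by eventually constant sequences. Hence, for all large $j$,
 \[
  \partial\Big(\sum_i\hat\sigma_i\Pi R_i+\Pi\widehat Q\Big)
  =\partial\Big(\sum_i\sigma_{i,j}\Pi R_i+Q_j\Big)\qquad\text{in }U''.
 \]
 Fix such a $j$ and put $\tau_i:=\hat\sigma_i-\sigma_{i,j}\in\widehat\GG$. Since
 $\partial R_i=\partial\Pi R_i-\partial R_i'$, in $U''$ we have
 \[
  \partial(\widehat Y-P_j)=\partial\Big(\widehat Q+\sum_i\tau_iR_i\Big)
  =\partial\Big(\widehat Q+Q_j-\Pi\widehat Q-\sum_i\tau_iR_i'\Big).
 \]
 Let $\widehat Y'$ be the chain in the last bracket. Its mass is at most
 $C_n\eps$ for large $j$.
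\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
 We begin with a criterion. Suppose that $T$ is a $\GG$-chain with
 $\partial T=\Sing(u)$ in $\Omega$. Suppose also that, for some $j$ and a set of
 $y\in B_{\delta_0}$ of positive measure, the projected homotopy between $u$ and
 $\varphi_j$ is defined on $y+X_0^{p-1}$ and
 \begin{equation}\label{match}
  T\cdot(y+F)=c_j(y+F)\qquad\text{for all $p$-simplices $F$ of }X_0.
 \end{equation}
 For these $y$, the map $w_T(y+\iota)$ is homotopic to $\varphi_j\circ(y+\iota)$
 on $X_0^p$, so it extends to $X_0$. By Lemma~\ref{l:global}(ii), $T$ is a
 connection.

 If the bounded subsets of $\G$ are finite, then $\widehat\GG=\GG$. By
 \eqref{That}, the chain $T:=\widehat T\mres\Omega$ satisfies the criterion, and
 \eqref{measureineq} completes the proof.

 In the general case, fix $\eps>0$ and open sets
 $U=U_0\Supset U_1\Supset\cdots$ that contain $\overline\Omega$. Starting from
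 $\widehat T_0:=\widehat T$, apply Lemma~\ref{l:descent} repeatedly, with
 tolerance $2^{-m}\eps$ at step $m$. We obtain $\GG$-chains $P^m$ and
 $\widehat\GG$-chains $\widehat T_{m+1}$ with
 \[
  \partial\widehat T_m=\partial(P^m+\widehat T_{m+1})\ \text{ in }U_{m+1},
  \qquad\M(\widehat T_{m+1})\le C2^{-m}\eps.
 \]
 The first identity shows that $\widehat T_{m+1}$ again satisfies the hypothesis
 of the lemma. Taking the index large at each step, we also have
 $\M(P^m)\le C2^{-m}\eps$ for $m\ge1$, and
 $\|P^0\|(\Omega)\le\|\widehat T\|(\Omega)+2\eps$. The series
 $T:=\sum_{m\ge0}P^m\mres\Omega$ converges in mass. By \eqref{area} and
 \eqref{measureineq},
 \[
  \partial T=\Sing(u)\ \text{ in }\Omega,\qquad D_p(u)+\M(T)\le\mu(\Omega)+C\eps.
 \]

 It remains to check \eqref{match}. The chain $P^0$ is the $j$-th term of an
 elementary chain $\widehat P$ with $\M(\widehat T-\widehat P)\le\eps$, and $j$
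 can be taken as large as we wish. Let $F$ run over the $p$-simplices of $X_0$.
 By \eqref{area} and \eqref{That}, we have $c(y+F)=\widehat P\cdot(y+F)$ outside
 a subset of $B_{\delta_0}$ of measure $C\eps$. If $j$ is large, it follows that
 $c_j(y+F)=P^0\cdot(y+F)$, and that the projected homotopy is defined, outside a
 set of measure $C\eps$. Finally, $P^0\cdot(y+F)=T\cdot(y+F)$ outside a set of
 measure $C\eps$. The constants do not depend on $\eps$ or $j$. So $T$ is a
 connection when $\eps$ is small, and we conclude by letting $\eps\to0$.
\end{proof}

\section{Removing the singularities along a connection}\label{s:upper}

We now prove the upper bound.

\begin{prop}\label{p:upper}
 If $T$ is a connection for $u$, then $\Db(u)\le D_p(u)+\M(T)$.
\end{prop}

The proof iterates the following lemma, which converts most of the mass of $T$
into energy.

\begin{lemma}\label{l:onestep}
 Let $T$ be a connection for $u$ and let $\eps>0$. There exist
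 $u'\in W^{1,p}(\Omega,\NN)$, a connection $T'$ for $u'$ and a compact set
 $A\subseteq\Omega$ such that $u'=u$ outside $A$ and
 \[
  |A|+\int_A|\nabla u|^p\dd x\le\eps,\qquad
  \int_A|\nabla u'|^p\dd x\le\M(T)+\eps,\qquad\M(T')\le\eps.
 \]
\end{lemma}
\begin{proof}
 Fix $0<\eta<1/10$. The constants $C$ depend only on $n$ and $p$, while $C_\eta$
 may also depend on $\eta$.

 Let $x_0$ be a point at which \eqref{leb} holds and $\sigma:=\theta(x_0)\ne0$.
 We work in a small ball $B_r(x_0)$, which we rescale to $B:=B_1$. Both energy
 and mass scale as $r^k$. Let $W$ be the tangent plane of $\Gamma$ at $x_0$,
 write $x=(x',x'')\in W\times W^\perp$, and put $T_1:=T-\sigma\cur\Gamma$. If $r$
 is small, then in $B_2$ the manifold $\Gamma$ is the graph of a function
 $\phi\colon W\to W^\perp$ with $\|\phi\|_{C^1}\le\eta^2$, and
 \begin{equation}\label{goodball}
  \omega_k|\sigma|\le(1+\eta)\|T\|(B).
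 \end{equation}
 Moreover, $\|T_1\|(B)\to0$ as $r\to0$. Since $\Gamma$ has no boundary in $B$,
 we have $\partial T_1=\Sing(u)$ in $B$.

 \step1{opening}
 Let $\Phi(x):=\rho(|x|)x/|x|$, where $\rho$ is continuous, vanishes on
 $[0,1-\eta/2]$, is smooth with $\rho'\ge1$ on $[1-\eta/2,+\infty)$, and
 satisfies $\rho(t)=t$ for $t\ge1-\eta/4$. For $|z|<\eta/8$ put
 $\Phi_z(x):=z+\Phi(x-z)$. This map is constant on $B_{1-\eta}$ and is the
 identity near $\partial B$. It restricts to an orientation-preserving
 diffeomorphism from $B\setminus\overline B_{1-\eta/2}(z)$ onto
 $B\setminus\{z\}$, whose inverse has gradient at most $C/|x-z|$. Let $T_z$ be
 the image of $T_1\mres(B\setminus\{z\})$ under the inverse. By Fubini's theorem,
 and because $k<n$,
 \begin{equation}\label{opening}
  \fint_{B_{\eta/8}}\int_B|\nabla(u\circ\Phi_z)|^p\dd x\dd z
  \le C_\eta\int_B|\nabla u|^p\dd x,\qquad
  \fint_{B_{\eta/8}}\M(T_z)\dd z\le C_\eta\|T_1\|(B).
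 \end{equation}
 The first estimate is proved for smooth vector-valued maps and extended by
 density. We use the liftings $\tilde u\circ\Phi_z$ to identify the coefficients
 of $u\circ\Phi_z$ with those of $u$.

 We claim that $\partial T_z=\Sing(u\circ\Phi_z)$ in $B$ for a.e.\ $z$. Let
 $\Sigma$ be a rational $(p+1)$-simplex and, for $v\in\R^n$, let
 $\gamma_v:=\Phi(v+\cdot)$ on $\Sigma$. For every $v$ and a.e.\ $z$ we have
 \[
  T_1\cdot\partial(z+\gamma_v)=\Sing(u)(z+\gamma_v).
 \]
 With $y:=v+z$ we have $z+\gamma_v=\Phi_z(y+\cdot)$. So the right-hand side is
 $\Sing(u\circ\Phi_z)(y+\Sigma)$. If $z$ is not in the rectifiable set that
 carries $T_1$, then $\Phi_z$ matches the intersection points and their signs,
 and the left-hand side is $T_z\cdot\partial(y+\Sigma)$. The claim follows from
 Fubini's theorem and Lemma~\ref{l:simplices}. We fix such a $z$, for which both
 integrands in \eqref{opening} are at most three times their means.

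 \step2{inserting a dipole}
 Let $z_0$ be the value of $u\circ\Phi_z$ on $B_{1-\eta}$. By (N), choose a map
 $b$ with base point $z_0$, class $\pm\sigma$ and energy at most
 $(1+\eta)|\sigma|$. Let $\Delta:=W\cap B_{1-2\eta}$ and
 $\ell(x'):=\eta(1-2\eta-|x'|)$. Define
 \[
  u'(x):=b\big(x''/\ell(x')\big)\qquad\text{if }x'\in\Delta\text{ and }|x''|<\ell(x'),
 \]
 and $u':=u\circ\Phi_z$ elsewhere in $B$. The modified region lies in
 $B_{1-2\eta}$. In $B_{1-\eta}$ the map $u'$ is locally Lipschitz outside
 $\partial\Delta$, a set of codimension $p+1$. Its energy there is at most
 $(1+\eta^2)^{p/2}\omega_k\int|\nabla b|^p$. Thus $u'\in W^{1,p}$ and, by
 \eqref{goodball},
 \begin{equation}\label{ballenergy}
  \int_B|\nabla u'|^p\dd x\le C_\eta\int_B|\nabla u|^p\dd x+(1+C\eta)\|T\|(B).
 \end{equation}
 Since $p\ge2$, the liftings of $b$ are constant outside the unit ball. So $u'$
 has the same system of coefficients as $u$.

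 In $B_{1-\eta}\setminus\partial\Delta$ we have $u'=b\circ q$, where $q$ is the
 continuous map into $\R^p\cup\{\infty\}$ that equals $x''/\ell(x')$ for
 $x'\in\Delta$ and $\infty$ otherwise. As $q^{-1}(0)=\Delta$, the degree of $q$
 on $y+\partial\Sigma$ is $\pm\cur\Delta\cdot\partial(y+\Sigma)$ for a.e.\ $y$,
 with a fixed sign. We choose the sign of the class of $b$ so that
 $\Sing(u')=\partial(-\sigma\cur\Delta)$ in $B_{1-\eta}$.

 Let $\Gamma'$ be the graph of $\chi\phi$, where $\chi$ is a cut-off function
 with $\chi=0$ on $\Delta$, $\chi=1$ for $|x'|\ge1-\eta$, and
 $|\nabla\chi|\le2/\eta$. In $B$ we set
 \[
  T':=T_z+\sigma\big(\cur{\Gamma'}-\cur\Delta\big).
 \]
 Near $\partial B$ we have $(u',T')=(u,T)$. The relation $\partial T'=\Sing(u')$
 holds in $B\setminus\overline B_{1-2\eta}$ by Step~1. It also holds in
 $B_{1-\eta}$, where $T_z$ vanishes. By locality, it holds in $B$. The area of
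 $(\Gamma'\setminus\Delta)\cap B$ is at most $C\eta$. So, if $r$ is small enough,
 \begin{equation}\label{ballmass}
  \|T'\|(B)\le C_\eta\|T_1\|(B)+C\eta|\sigma|\le C\eta\|T\|(B).
 \end{equation}

 \step3{covering}
 The construction applies at $\|T\|$-a.e.\ point and for all small radii. Let
 $r_0>0$. By the Besicovitch covering theorem, there are finitely many such
 balls, with disjoint closures and radii $r_i\le r_0$, that carry all the mass of
 $T$ except at most $\eta$. Let $A$ be the union of their closures. We perform
 the construction in each ball and leave $(u,T)$ unchanged elsewhere. By
 locality, $\partial T'=\Sing(u')$ in $\Omega$.

 By \eqref{goodball}, $\sum_ir_i^k\le C\M(T)/\alpha$, so
 $|A|\le Cr_0^p\M(T)/\alpha$. The required estimates follow from
 \eqref{ballenergy} and \eqref{ballmass}, on choosing first $\eta$ and then
 $r_0$ small.

 Finally, let $f\colon X\to\Omega$ be Lipschitz. Since $p<n$, a small translate
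 of $f(X^p)$ misses the centres of the balls. Pushing radially away from the
 centres, we find $f'$ homotopic to $f$ with $f'(X^p)\cap A=\varnothing$. For
 small $y$, the corrected maps of $(u',T')$ and $(u,T)$ along $y+f'$ coincide.
 By Lemma~\ref{l:global}(i), $T'$ is a connection for $u'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
 Fix $\eps>0$ and let $(u_0,T_0):=(u,T)$. For $m\ge1$, obtain $(u_m,T_m)$ from
 $(u_{m-1},T_{m-1})$ by Lemma~\ref{l:onestep}, with $2^{-m}\eps$ in place of
 $\eps$. For $m\ge2$ we have
 $\|u_m-u_{m-1}\|_{W^{1,p}}\le C(2^{-m}\eps)^{1/p}$. So $u_m$ converges strongly
 in $W^{1,p}$ to a map $v$, and
 \[
  |\{v\ne u\}|\le\eps,\qquad D_p(v)\le D_p(u)+\M(T)+2\eps.
 \]
 Let $f$ be a Lipschitz map on a finite complex $X$. Since
 $\sum_m\M(T_m)<+\infty$, \eqref{area} shows that for a.e.\ $y$ the indices of
 $T_m$ on the $p$-cells of $y+f$ vanish for large $m$. For such $m$, the class
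 of $u_m\circ(y+f)$ on $X^p$ extends to $X$. By (S1) and (S2), so does the class
 of $v\circ(y+f)$. Thus $0$ is a connection for $v$, and
 Proposition~\ref{p:HL} shows that $v$ is a strong limit of smooth maps. We
 conclude by letting $\eps\to0$.
\end{proof}

\section{Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:flat}}
\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
 Proposition~\ref{p:upper} gives $\Db(u)\le D_p(u)+\LL(u)$. If $\Db(u)$ is
 finite, choose smooth maps $\varphi_j\to u$ with $D_p(\varphi_j)\to\Db(u)$ and
 $|\nabla\varphi_j|^p\dd x\rightharpoonup^*\mu$ in $\Omega$. Then
 $\mu(\Omega)\le\Db(u)$, and Proposition~\ref{p:lower} gives the opposite
 inequality. This proves (i). Statement (ii) is Lemma~\ref{l:global}(iii). The
 first part of (iii) is contained in Proposition~\ref{p:lower}. Applied to the
 sequence above, it yields a connection with $\M(T)\le\Db(u)-D_p(u)=\LL(u)$.
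\end{proof}

For the corollary, we recall some definitions and facts from
\cite[Section~2]{CO}. For a polyhedral $0$-chain $S$, the norm $\F_\Omega(S)$ is
the infimum of $\M(A)+\M(B)$ over the polyhedral decompositions
$S=A+\partial B$ in $\Omega$. Flat chains form the completion for this norm.
They embed in the group of intersection chains. An intersection chain is
determined by its indices on almost all cubes with sides parallel to the axes,
and flat convergence implies convergence in measure of these indices. The
singular set of \cite{CO} is the intersection chain whose index on a.e.\ cube
$Q$ is the class of $u$ on $\partial Q$, that is, our $\Sing(u)(Q)$. Finally,
$\overline\F_\Omega\le\F_\Omega\le C_n\overline\F_\Omega$ on flat chains.

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
 We set $\F_\Omega:=+\infty$ on chains that are not flat. By
 Theorem~\ref{th:main}(i) and the facts above, it suffices to prove that
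 \begin{equation}\label{FL}
  \F_\Omega(\Sing(u))\le\LL(u)\le\max\{1,\diam\Omega\}\,\F_\Omega(\Sing(u)).
 \end{equation}
 Let $T$ be a connection and $\eps>0$. By density, we can write $T=\sum_mT_m$,
 where $\sum_m\M(T_m)\le\M(T)+\eps$ and each $T_m$ is a finite sum of disjoint
 $C^1$-arcs with constant multiplicities. Replacing the arcs by their chords, we
 see that $\F_\Omega(\partial T_m)\le\M(T_m)$. Hence $\sum_m\partial T_m$ is a
 flat chain of norm at most $\M(T)+\eps$. Its index on a.e.\ cube $Q$ is
 $T\cdot\partial Q=\Sing(u)(Q)$. This proves the first inequality in \eqref{FL}.

 Conversely, suppose that $\Sing(u)$ is flat. Write it as a series
 $\sum_m(A_m+\partial B_m)$ of polyhedral chains with
 $\sum_m(\M(A_m)+\M(B_m))\le\F_\Omega(\Sing(u))+\eps$. Replace each point of
 $A_m$ in $\Omega$ by a segment that reaches it from a nearest point of
 $\partial\Omega$. Adding these segments and the chains $B_m\mres\Omega$, we
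 obtain a chain $T$ with
 \[
  \M(T)\le\max\{1,\diam\Omega\}\big(\F_\Omega(\Sing(u))+\eps\big).
 \]
 By construction, the additive function $e(K):=\Sing(u)(K)-T\cdot\partial K$
 vanishes on almost every cube with sides parallel to the axes.

 Let $\Sigma$ be an $n$-simplex, and cut it by a grid of size $r$. For a.e.\ $r$
 and a.e.\ $y$, the cubes contained in $\Sigma$ do not contribute to
 $e(y+\Sigma)$. The rest of $\Sigma$ is a union of $O(r^{-p})$ simplices of
 diameter at most $\sqrt n\,r$. By \eqref{Ssmall} and Lemma~\ref{l:index}(ii),
 \[
  |\{y\colon e(y+\Sigma)\ne0\}|\le O(r^{-p})\,o(r^p).
 \]
 Letting $r\to0$ and using Lemma~\ref{l:simplices}, we find
 $\partial T=\Sing(u)$. The second inequality in \eqref{FL} now follows from
 Theorem~\ref{th:main}(ii).
\end{proof}

\end{document}
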